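# The Statistical Query Complexity of Independent Component Analysis

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the statistical query complexity of independent component analysis when all $d$ sources are non-Gaussian. For identically distributed, symmetric, sub-Gaussian sources with nonzero kurtosis, recovery from $Q$ queries is possible exactly when the oracle's sample parameter is at least of order $\min\{d^3/\log Q,\ (d/\log Q)^4\}$. This rate is sharp up to constants, from polynomially many to exponentially many queries. It covers learning a rotated cube and complete orthogonal dictionary learning. The upper bound comes from a two-stage procedure that tolerates adversarial errors. The lower bound comes from a new concentration inequality for randomly rotated product measures, which needs neither a density nor a Gaussian direction. We also find the exact tolerance exponent for sources that match more Gaussian moments, and give an application to neural networks with Gaussian initialization.

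## 1 Introduction

Independent component analysis (ICA) is a basic tool of signal processing and unsupervised learning [9, 20]. After whitening, the model is

$$X=US=\sum_{i=1}^d S_iu_i. \tag{1.1}$$

Here $U=(u_1,\dots,u_d)$ is an unknown orthogonal matrix and the sources $S_i$ are independent. The task is to recover the columns of $U$ up to order and sign. We study the case in which the sources share one non-Gaussian law $\mu$. Two well-known problems have this form.

- *Learning a parallelepiped.* If $\mu$ is uniform, then $X$ is uniform on a rotated cube. This problem goes back to Frieze, Jerrum and Kannan [16] and underlies attacks on lattice signatures [24].
- *Complete dictionary learning.* If $\mu$ is Bernoulli–Gaussian, then $X$ is a sparse combination of the atoms of an orthogonal dictionary [26].

Many ICA methods use the data only through averages of adaptively chosen functions. The statistical query (SQ) model [15, 22] formalizes this access. An oracle $\mathrm{VSTAT}(n)$ returns each expectation with the accuracy that $n$ samples would give, but with an arbitrary error of that size. SQ lower bounds are well developed when a few non-Gaussian directions are hidden among Gaussian ones [10, 11]. Such instances violate the identifiability condition of ICA, which allows at most one Gaussian source. To our knowledge, the SQ complexity of (1.1) itself has remained open, even for the cube.

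We settle this problem for symmetric sub-Gaussian sources with nonzero kurtosis. Our procedure has two stages:

(i) find a warm start for a new column, using either random restarts or a randomized iteration that contracts an $\ell_1$ norm;

(ii) refine the warm start by tensor power iteration.

For $d^{C}\le Q\le e^{cd}$, it recovers all columns from $Q$ queries once $n$ is a large constant multiple of

$$n^*(Q)=\min\left\{\frac{d^3}{\log Q},\ \frac{d^4}{\log^4Q}\right\}. \tag{1.2}$$

We prove a matching lower bound. If $n$ is a small constant multiple of $n^*(Q)$, no algorithm finds a direction better than a random guess. In particular, the threshold with polynomially many queries is $d^3/\log d$.

The usual proofs of SQ lower bounds do not apply here. Pairwise correlation arguments need a finite $\chi^2$-divergence from a reference law, and for $\pm1$ sources the law of $X$ is singular with respect to its rotational average. The argument of [10] removes the $\chi^2$ condition, but needs a low-dimensional hidden subspace with a Gaussian complement. We instead expand each query in spherical harmonics. A Gaussian Hölder inequality controls the high degrees through the Gram matrix of independent samples. Symmetry reduces the low degrees to sums of independent heavy-tailed variables. The two terms in the moment inequality for such sums [18, 19] produce the two regimes in (1.2).

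The closest work on high-dimensional ICA is by Auddy and Yuan [7]. They show that the sample complexity is linear in $d$ without computational restrictions, and quadratic up to logarithms for low-degree polynomial algorithms. Ricci, Bardone and Goldt [25] analyze FastICA and stochastic gradient descent with a single non-Gaussian direction. Dudeja and Hsu [12] determine SQ thresholds for tensor PCA and observe that they can exceed the sample sizes needed by efficient estimators. Spherical harmonics were used for sampling theorems by Klartag and Regev [23], and for SQ bounds in single-index models by Joshi et al. [21].

Section 2 collects notation and cited results. Section 3 gives the procedure, and Section 4 the main theorems and key lemmas. Section 5 treats gradient descent, Section 6 treats sources that match more Gaussian moments, and Section 7 discusses limitations. All proofs are in the appendices.

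## 2 Preliminary

We write $|\cdot|$ for the Euclidean or Frobenius norm, $|\cdot|_1$ for the $\ell_1$ norm, and $\|\xi\|_p=(\mathbb E|\xi|^p)^{1/p}$. The positive constants $c,C$ may change from line to line. They depend only on $\mu$, and on the parameters $k,m,\varepsilon$ where these appear. The dimension $d$ is always larger than such a constant.

A *query* is a measurable function $\phi:\mathbb R^d\to[0,1]$. Let $p=\mathbb E\phi(X)$. The oracle $\mathrm{VSTAT}(n)$ may return any number within $\max\{1/n,\sqrt{p(1-p)/n}\}$ of $p$. The oracle $\mathrm{STAT}(\tau)$ may return any number within $\tau$ of $p$. Algorithms may be adaptive and randomized.

A *harmonic of degree $\ell$* is a polynomial $H(x)=\langle A,x^{\otimes\ell}\rangle$ with $A$ symmetric and traceless. Let $\|\cdot\|_{\mathbb S}$ be the $L^2$ norm for the uniform probability measure on the unit sphere. For $g\sim N(0,I_d)$ and $\ell\le d$,

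$$\mathbb EH(g)^2=\ell!\,|A|^2=\mathbb E|g|^{2\ell}\,\|H\|_{\mathbb S}^2\le(3d)^\ell\|H\|_{\mathbb S}^2. \tag{2.1}$$

Every square-integrable $f$ on the sphere has an orthogonal expansion $\sum_\ell f_\ell$ into harmonics. For a Haar matrix $U$ and unit vectors $\theta,\theta'$, the Funk–Hecke and Laplace formulas [6, Chapter 2] give

$$\mathbb Ef(U\theta)h(U\theta')=\sum_\ell\langle f_\ell,h_\ell\rangle_{\mathbb S}\,P_\ell(\langle\theta,\theta'\rangle),\qquad P_\ell(t)=\mathbb E\big(t+\mathrm i\xi\sqrt{1-t^2}\big)^\ell. \tag{2.2}$$

Here $\xi$ is one coordinate of a uniform unit vector in $\mathbb R^{d-1}$.

We use Gaussian hypercontractivity: $\|f\|_p\le p^{\ell/2}\|f\|_2$ for $p\ge2$ and any polynomial $f$ of degree $\ell$ in Gaussian variables. We also use the following published results. In Facts 3 and 4, $\mu$ is centered, sub-Gaussian and of variance one.

**Fact 1** ([8, Theorem 1]). If $x_1,\dots,x_p$ are standard Gaussian vectors, jointly Gaussian with joint covariance at most $2I$, then $\mathbb E\prod_a|f_a(x_a)|\le\prod_a\|f_a(x_a)\|_2$ for measurable $f_a$.

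**Fact 2** ([18, Lemma 6], based on [19]). Let $\beta>1$. If $\xi_1,\dots,\xi_d$ are independent and centered, with $\|\xi_i\|_r\le r^\beta$ for all $r\ge2$, then $\|\sum_i\xi_i\|_p\le C_\beta(\sqrt{pd}+p^\beta)$ for $p\ge2$.

**Fact 3** ([28, Theorem 4.6.1], integrated). If $B$ is a $p\times d$ matrix with independent entries of law $\mu$, and $p\le r\le d$, then $(\mathbb E\|BB^\top/d-I\|_{\rm op}^r)^{1/r}\le C\sqrt{r/d}$.

**Fact 4** ([4, Theorem 1.4]). For $S\sim\mu^{\otimes d}$, a polynomial $f$ of degree $k$, and $r\ge2$, we have $\|f(S)-\mathbb Ef(S)\|_r\le C\sum_{j=1}^kr^{j/2}|\mathbb E\nabla^jf(S)|$.

## 3 Estimating the Mixing Matrix via Statistical Queries

Let $\kappa=\mathbb ES_1^4-3\ne0$. For unit vectors $w,v$, define

$$T(w,v)=\sum_{i=1}^d\langle w,u_i\rangle^2\langle v,u_i\rangle u_i.$$

This vector is determined by fourth moments, since for every $a$,

$$\mathbb E\big[\langle w,X\rangle^2\langle v,X\rangle\langle a,X\rangle\big]=\langle v,a\rangle+2\langle w,v\rangle\langle w,a\rangle+\kappa\langle T(w,v),a\rangle. \tag{3.1}$$

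An integer $b\in[1,d]$ trades queries for accuracy.

**Lemma 1 (Moment estimation).** *Under Conditions 1 and 2 below, at most $Cd\,5^b\log(2n)$ queries to $\mathrm{VSTAT}(n)$ yield a vector $\widehat T(w,v)$ with*

$$|\widehat T(w,v)-T(w,v)|\le\eta:=C_0\sqrt{d/(bn)},$$

*where $C_0$ depends only on $\mu$.*

A *power step* replaces $w$ by $\widehat T(w,w)$, normalized to unit length. A zero vector is normalized arbitrarily. Set

$$b=\lfloor(\log Q)/6\rfloor,\qquad N_0=\lceil C\log(1/\eta)\rceil,\qquad N_1=\lceil600\log d\rceil.$$

The procedure keeps a list $\mathcal L$ of estimated columns, initially empty. It repeats the round below until the list has $d$ elements or the query budget is spent.

### 3.1 Initialization

**Step 1: Generating candidates.** If $b>d^{1/3}$, apply $N_0$ power steps to a uniform random unit vector. The result is the only candidate.

If $b\le d^{1/3}$, start from any unit vector $w$ orthogonal to $\mathcal L$. Repeat $N_1$ times: draw a fresh uniform unit vector $v$ and replace $w$ by the normalization of

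$$\widehat T(w,v)-\sum_{\hat u\in\mathcal L}\langle w,\hat u\rangle^2\langle v,\hat u\rangle\hat u. \tag{3.2}$$

The starting vector and all iterates are candidates. The random vector $v$ breaks ties among the columns, which the oracle could otherwise maintain.

**Step 2: Screening.** Select the first candidate $w$ with $\langle\widehat T(w,w),w\rangle\ge0.92$ and $|\langle w,\hat u\rangle|\le1/2$ for all $\hat u\in\mathcal L$. If there is none, end the round.

### 3.2 Power Refinement

**Step 3: Updating the list.** Apply $N_0$ power steps to the selected candidate and append the result to $\mathcal L$. These steps do not subtract earlier estimates, so errors do not accumulate from one column to the next.

## 4 Theoretical Analysis

### 4.1 Assumptions

**Condition 1 (Source law).** The sources are i.i.d. with a fixed symmetric sub-Gaussian law $\mu$ of variance one.

**Condition 2 (Kurtosis).** $\kappa\ne0$.

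Both conditions hold for standardized uniform, $\pm1$ and Bernoulli–Gaussian sources. The law $\mu$ is known to the algorithm. The lower bound uses only Condition 1.

### 4.2 Main Theoretical Results

**Theorem 1 (Upper bound).** *Suppose Conditions 1 and 2 hold, $d^C\le Q\le e^d$, and $Cn^*(Q)\le n\le Q$. For every $U$ and every $\mathrm{VSTAT}(n)$ oracle, the procedure makes at most $Q$ queries. With probability at least $0.99$ it returns $d$ vectors that satisfy, up to order and signs,*

$$\max_i|\hat u_i-u_i|\le\min\left\{0.1,\ C'\sqrt{\frac{d}{n\log Q}}\right\},$$

*where $C'$ depends only on $\mu$.*

The restriction $n\le Q$ does not affect the threshold, because $\mathrm{VSTAT}(n)$ is also a valid oracle for every smaller parameter.

**Theorem 2 (Lower bound).** *Suppose Condition 1 holds, $d\le Q\le e^{cd}$, and $n\le c\,n^*(Q)$. Let $U$ be Haar distributed. There is a $\mathrm{VSTAT}(n)$ oracle such that the unit vector $\hat w$ returned by any algorithm with at most $Q$ queries satisfies*

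$$\max_i|\langle\hat w,u_i\rangle|\le2\sqrt{\frac{\log d}{d}}$$

*with probability at least $1-C/d$.*

Together, the theorems show that for $d^C\le Q\le e^{cd}$, the least $n$ that permits recovery is of order $n^*(Q)$. Finding one column and finding all columns have the same threshold.

**Remark 1 (The two regimes).** The transition is at $\log Q\asymp d^{1/3}$. Below it, the useful signal is the combined effect of all $d$ sources. Above it, one can afford to search for a direction in which a single source dominates.

**Remark 2 (Comparison with sample-based estimators).** The polynomial-time estimator of [7] needs only about $d^2$ samples. Theorem 2 shows that this cannot be achieved from worst-case guarantees on individual averages. ICA therefore separates the SQ model from polynomial-time estimation by a factor $d^{1-o(1)}$.

### 4.3 Key Lemmas: Concentration under a Random Rotation

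We allow a label, which is needed in Section 5. Let $\mathcal D$ be the group of signed permutation matrices with an even number of minus signs. Let $Y=y(S)$, where $y(gs)=y(s)$ for all $g\in\mathcal D$. For ICA, take $y$ constant. Given a bounded measurable $\phi$ and a Haar matrix $U$ independent of $S$, put

$$F(U)=\mathbb E_S\,\phi(US,Y),\qquad\sigma^2=\mathbb E_{U,S}\,\phi(US,Y)^2.$$

Write $Z=(|S|,Y)$ and $\theta=S/|S|$, with $\theta$ arbitrary if $S=0$. Expand the function $\phi_Z(x)=\phi(|S|x,Y)$ on the sphere as $\sum_\ell H_{Z,\ell}$, and set

$$F_\ell(U)=\mathbb E_SH_{Z,\ell}(U\theta),\qquad F_{\ge m}=F-\sum_{\ell<m}F_\ell.$$

Then $F_0=\mathbb EF$ and $\sum_\ell\mathbb E\|H_{Z,\ell}\|_{\mathbb S}^2=\sigma^2$.

**Lemma 2 (High-degree harmonics).** *Suppose Condition 1 holds and $\phi(x,y)=0$ whenever $|x|^2<d/2$. Fix an integer $m\ge1$. Then $\|F_{\ge m}\|_2\le C\sigma d^{-m/4}$, and for $1\le q\le cd$,*

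$$\mathbb P\big(|F_{\ge m}|>C\sigma(q/d)^{m/4}\big)\le2e^{-q}.$$

**Lemma 3 (Rotated product measures).** *Suppose Condition 1 holds. For every bounded measurable $\phi$, we have $\operatorname{Var}F\le C\sigma^2/d^3$, and for $1\le q\le cd$,*

$$\mathbb P\left(|F-\mathbb EF|>C\sigma\Big(\frac{\sqrt q}{d^{3/2}}+\frac{q^2}{d^2}\Big)\right)\le5e^{-q}.$$

## 5 Application to Gradient Descent with Gaussian Initialization

Let $S$ be uniform on $\{\pm1\}^d$ and let $Y=\prod_iS_i$ be the full parity. Abbe et al. [2] showed that this target can be learned from a $\pm1$ initialization. They also proved a superpolynomial lower bound for Gaussian initialization, for two-layer ReLU networks with the correlation loss. Lemma 3 gives a polynomial lower bound for every depth and every loss.

Consider a differentiable network $f(x;\vartheta)=h(Wx;a)$ with parameters $\vartheta=(W,a)$. Initially, $W$ has i.i.d. centered Gaussian entries and is independent of $a$. For a differentiable loss and step sizes $\gamma_t>0$, train by

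$$\vartheta_{t+1}=\vartheta_t-\gamma_t\Big(\mathbb E_S\,\mathrm{clip}_R\big[\nabla_\vartheta\,\mathrm{loss}(f(S;\vartheta_t),Y)\big]+\xi_t\Big).$$

Here $\mathrm{clip}_R$ is the projection onto the Euclidean ball of radius $R$, and the $\xi_t$ are independent $N(0,\nu^2I)$ vectors.

**Corollary 1.** *After $N$ steps,*

$$\mathbb P\big(\operatorname{sign}f(S;\vartheta_N)=Y\big)\le\frac12+\frac{CR\sqrt N}{\nu\,d^{3/2}}.$$

## 6 Sources that Match More Gaussian Moments

Algorithms for general sources have a cost that grows exponentially with the order of the cumulant they use [17]. We show that in the SQ model this is unavoidable even when every source is non-Gaussian, and we find the exponent.

**Theorem 3 (Higher-order threshold).** *Suppose Condition 1 holds and $\mu$ has a bounded density. Let $k\ge4$ be the first order, necessarily even, at which the moments of $\mu$ and $N(0,1)$ differ. Fix $\varepsilon\in(0,1)$.*

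(i) *If $\tau\le d^{-(k+2)/4-\varepsilon}$, then $d^{C}$ queries to $\mathrm{STAT}(\tau)$ recover all columns to error $1/d$ with probability at least $0.99$.*

(ii) *If $\tau\ge d^{-(k+2)/4+\varepsilon}$, then the conclusion of Theorem 2 holds for algorithms with at most $\exp(d^c)$ queries to $\mathrm{STAT}(\tau)$.*

**Remark 3.** Following [11], let $A$ have the $(k/2)$-point Gauss–Hermite law and let $g$ be an independent standard Gaussian. The source $\sqrt{1-s^2}\,A+sg$ satisfies the hypotheses for $0<s<1$. Its total variation distance from $N(0,1)$ tends to one as $s\to0$. Thus no fixed polynomial bounds the SQ complexity of ICA, even for identical sources that are far from Gaussian in total variation.

## 7 Discussions

For nonzero kurtosis, the trade-off between queries and accuracy is determined up to constants. For $k>4$ we obtain only the exponent, and only for sources with a bounded density. We do not treat asymmetric sources or sources with different laws, for which harmonics of degree below four need not vanish. The exponent in the requirement $Q\ge d^C$ is large and has not been optimized. Finally, the lower bounds concern oracle access and do not restrict estimators that see the samples.

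## References

1. E. Abbe and E. Boix-Adserà. On the non-universality of deep learning: quantifying the cost of symmetry. *NeurIPS*, 2022.
2. E. Abbe, E. Cornacchia, J. Hązła and D. Kougang-Yombi. Learning high-degree parities: the crucial role of the initialization. *ICLR*, 2025.
3. E. Abbe and C. Sandon. On the universality of deep learning. *NeurIPS*, 2020.
4. R. Adamczak and P. Wolff. Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. *Probab. Theory Related Fields*, 2015.
5. A. Anandkumar, R. Ge, D. Hsu, S. Kakade and M. Telgarsky. Tensor decompositions for learning latent variable models. *JMLR*, 2014.
6. K. Atkinson and W. Han. *Spherical Harmonics and Approximations on the Unit Sphere*. Springer, 2012.
7. A. Auddy and M. Yuan. Large dimensional independent component analysis: statistical optimality and computational tractability. arXiv:2303.18156.
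8. W.-K. Chen, N. Dafnis and G. Paouris. Improved Hölder and reverse Hölder inequalities for Gaussian random vectors. *Adv. Math.*, 2015.
9. P. Comon. Independent component analysis, a new concept? *Signal Processing*, 1994.
10. I. Diakonikolas, D. Kane, L. Ren and Y. Sun. SQ lower bounds for non-Gaussian component analysis with weaker assumptions. arXiv:2403.04744.
11. I. Diakonikolas, D. Kane and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. *FOCS*, 2017.
12. R. Dudeja and D. Hsu. Statistical query lower bounds for tensor PCA. *JMLR*, 2021.
13. D. Ellis, G. Kindler, N. Lifshitz and D. Minzer. Product mixing in compact Lie groups. *STOC*, 2024.
14. V. Feldman. Dealing with range anxiety in mean estimation via statistical queries. *ALT*, 2017.
15. V. Feldman, E. Grigorescu, L. Reyzin, S. Vempala and Y. Xiao. Statistical algorithms and a lower bound for detecting planted cliques. *J. ACM*, 2017.
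16. A. Frieze, M. Jerrum and R. Kannan. Learning linear transformations. *FOCS*, 1996.
17. N. Goyal, S. Vempala and Y. Xiao. Fourier PCA and robust tensor decomposition. *STOC*, 2014.
18. B. Hao, A. Zhang and G. Cheng. Sparse and low-rank tensor estimation via cubic sketchings. arXiv:1801.09326.
19. P. Hitczenko, S. Montgomery-Smith and K. Oleszkiewicz. Moment inequalities for sums of certain independent symmetric random variables. *Studia Math.*, 1997.
20. A. Hyvärinen. Fast and robust fixed-point algorithms for independent component analysis. *IEEE Trans. Neural Networks*, 1999.
21. N. Joshi, H. Koubbi, T. Misiakiewicz and N. Srebro. Learning single-index models via harmonic decomposition. *NeurIPS*, 2025.
22. M. Kearns. Efficient noise-tolerant learning from statistical queries. *J. ACM*, 1998.
23. B. Klartag and O. Regev. Quantum one-way communication can be exponentially stronger than classical communication. *STOC*, 2011.
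24. P. Nguyen and O. Regev. Learning a parallelepiped: cryptanalysis of GGH and NTRU signatures. *J. Cryptology*, 2009.
25. F. Ricci, L. Bardone and S. Goldt. Feature learning from non-Gaussian inputs: the case of independent component analysis in high dimensions. arXiv:2503.23896.
26. J. Sun, Q. Qu and J. Wright. Complete dictionary recovery over the sphere I. *IEEE Trans. Inform. Theory*, 2017.
27. J. Tropp. A comparison principle for functions of a uniformly random subspace. *Probab. Theory Related Fields*, 2012.
28. R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

## Appendix A. Proofs of the Key Lemmas

### A.1 Two Lemmas on Harmonics

Let $G$ be a $d\times d$ matrix of independent standard Gaussians, with polar decomposition $G=UP$. Then $U$ is Haar distributed and independent of $P$, and the law of $P$ is invariant under orthogonal conjugation. The case $\ell=1$ of the next lemma is a classical comparison (see [27]). A related coupling is used for higher degrees in [13].

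**Lemma 4.** *For every $\ell$ there is $\lambda_\ell\ge(d/3)^{\ell/2}$ such that $\mathbb E[H(Gx)\mid U]=\lambda_\ell H(Ux)$ for all $x$ and all harmonics $H$ of degree $\ell$.*

*Proof.* The map $f\mapsto\mathbb Ef(P\,\cdot)$ preserves homogeneous polynomials of degree $\ell$ and commutes with $O(d)$. Over $\mathbb C$, this space is a sum of pairwise inequivalent irreducible representations, one of which consists of the harmonics. By Schur's lemma, the map multiplies every harmonic by one scalar $\lambda_\ell$. Applying it to $H(U\,\cdot)$ gives the identity.

Let $\zeta=(e_1+\mathrm ie_2)/\sqrt2$. Take the harmonic $(\zeta^\top x)^\ell$ and evaluate the resulting polynomial identity at $x=\bar\zeta$. This gives

$$\lambda_\ell=\mathbb E\Big(\frac{P_{11}+P_{22}}2\Big)^\ell\ge(\mathbb EP_{11})^\ell.$$

If $\chi$ is a uniformly chosen eigenvalue of $P$, then $\mathbb E\chi=\mathbb EP_{11}$, $\mathbb E\chi^2=d$ and $\mathbb E\chi^4=d(2d+1)$. Hölder's inequality yields $\mathbb E\chi\ge(\mathbb E\chi^2)^{3/2}(\mathbb E\chi^4)^{-1/2}\ge\sqrt{d/3}$. ∎

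**Lemma 5.** *Let $H_1,\dots,H_p$ be harmonics of degree $\ell\ge1$, and let $\theta_1,\dots,\theta_p$ be unit vectors. Let $\Gamma$ be their Gram matrix with its diagonal set to zero. Then*

$$\Big|\mathbb E\prod_{a=1}^pH_a(G\theta_a)\Big|\le\|\Gamma\|_{\rm op}^{\ell p/2}\prod_{a=1}^p\|H_a(g)\|_2.$$

*Proof.* Expand the expectation by Wick's formula. A pairing that joins two indices of the same factor contributes zero, because the coefficient tensors are traceless. The expectation therefore depends only on the cross-covariances $\Gamma_{ab}I_d$.

For $s>\|\Gamma\|_{\rm op}$, we may thus replace $(G\theta_a)_a$ by $(\sqrt s\,x_a)_a$, where $(x_a)_a$ is centered Gaussian with covariance $(I+\Gamma/s)\otimes I_d$. This matrix is positive definite and at most $2I$. Apply homogeneity and Fact 1, and let $s\downarrow\|\Gamma\|_{\rm op}$. ∎

### A.2 Proof of Lemma 2

**Moments of one degree.** Let $\ell\ge1$, and let $p$ be even with $\ell p\le d$. Take independent copies $S^{(1)},\dots,S^{(p)}$ of $S$, with corresponding $\theta_a$, $Z_a$ and $\Gamma$. Lemma 4 and Jensen's inequality give

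$$\mathbb EF_\ell^p\le\lambda_\ell^{-p}\,\mathbb E\prod_{a=1}^pH_{Z_a,\ell}(G\theta_a)\le3^{\ell p}\,\mathbb E\Big[\|\Gamma\|_{\rm op}^{\ell p/2}\prod_{a=1}^p\|H_{Z_a,\ell}\|_{\mathbb S}\Big],$$

where the second step uses Lemma 5 and (2.1).

The product vanishes unless $|S^{(a)}|^2\ge d/2$ for all $a$. Let $B$ have rows $S^{(a)}$. On that event, $\Gamma$ is the off-diagonal part of $BB^\top/d$, multiplied on each side by a diagonal matrix of norm at most $\sqrt2$. Hence $\|\Gamma\|_{\rm op}\le4\|BB^\top/d-I\|_{\rm op}$. Cauchy–Schwarz, independence and Fact 3 with $r=\ell p$ now give

$$\|F_\ell\|_p\le\sigma\,(C\ell p/d)^{\ell/4}. \tag{A.1}$$

**Degrees up to $L=\lfloor c_1d\rfloor$.** Let $q\le c_1d$, where $c_1\le1/4$ is chosen below. For $m\le\ell\le L$, pick an even $p$ with $q+\ell\le\ell p\le q+3\ell$. By Markov's inequality, $\mathbb P(|F_\ell|>e^\ell\|F_\ell\|_p)\le e^{-q-\ell}$. So with probability at least $1-e^{-q}$,

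$$\sum_{\ell=m}^L|F_\ell|\le\sigma\sum_{\ell=m}^L\Big(\frac{C_1(q+\ell)}d\Big)^{\ell/4},$$

where $C_1$ does not depend on $c_1$. Choose $c_1$ with $2C_1c_1\le1/16$. The right side is then at most

$$\sigma\sum_{\ell\ge m}\Big(\frac{C_1q(1+\ell)}d\Big)^{m/4}2^{m-\ell}\le C\sigma(q/d)^{m/4}.$$

Summing (A.1) with $p=2$ in the same way gives $\sum_{\ell=m}^L\|F_\ell\|_2\le C\sigma d^{-m/4}$.

**Degrees above $L$.** By (2.2), $|P_\ell|\le1$. If $|t|\le1/2$ and $\ell>L$, then

$$|P_\ell(t)|\le2^{-\ell/2}+\mathbb P(|\xi|>1/2)\le e^{-cd}.$$

Let $S'$ be an independent copy of $S$, and let $\mathcal G$ be the event that $|S|^2,|S'|^2\ge d/2$. On $\mathcal G$, the inequality $|\langle\theta,\theta'\rangle|>1/2$ forces $|\langle S,S'\rangle|>d/4$. By Bernstein's inequality this has probability at most $e^{-cd}$. Therefore (2.2) and Cauchy–Schwarz give

$$\mathbb EF_{\ge L+1}^2\le\mathbb E\Big[\|\phi_Z\|_{\mathbb S}\|\phi_{Z'}\|_{\mathbb S}\,\mathbf 1_{\mathcal G}\sup_{\ell>L}|P_\ell(\langle\theta,\theta'\rangle)|\Big]\le\sigma^2e^{-2c_2d}$$

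for some $c_2>0$. Thus $|F_{\ge L+1}|\le\sigma e^{-c_2d/2}$ with probability at least $1-e^{-c_2d}$. Combining the two ranges proves the lemma for $q\le\min(c_1,c_2)\,d$. ∎

### A.3 Proof of Lemma 3

By Cauchy–Schwarz, the part of $\phi$ supported on $|x|^2<d/2$ contributes to $F$ a term with second moment at most $\sigma^2\,\mathbb P(|S|^2<d/2)\le\sigma^2e^{-cd}$. Chebyshev's inequality absorbs this term, at a cost of $e^{-q}$ in probability. We may therefore assume the hypothesis of Lemma 2. That lemma with $m=8$ handles $F_{\ge8}$, and it remains to treat $1\le\ell\le7$.

**Reduction by symmetry.** The law of $S$ and the value of $Z$ are invariant under $\mathcal D$. In the definition of $F_\ell$ we may thus replace $H_{Z,\ell}(Ux)$ by the harmonic

$$K(x)=|\mathcal D|^{-1}\sum_{g\in\mathcal D}H_{Z,\ell}(Ugx).$$

A monomial of degree at most seven with an odd exponent averages to zero: flip that coordinate together with one that does not occur. So $K=0$ for odd $\ell$. For even $\ell$, $K$ is a polynomial in the power sums $s_j=\sum_ix_i^j$ with $j\in\{2,4,6\}$.

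A harmonic divisible by $s_2$ is zero. Hence $K=0$ for $\ell=2$, and for $\ell=4,6$ it is a multiple of the corresponding harmonic

$$h_4=s_4-\frac{3s_2^2}{d+2},\qquad h_6=s_6-\frac{15s_4s_2}{d+8}+\frac{30s_2^3}{(d+4)(d+8)}.$$

The multiple is determined by $K(e_1)=d^{-1}\sum_iH_{Z,\ell}(u_i)$. Thus, for $\ell\in\{4,6\}$,

$$F_\ell(U)=\frac1d\sum_{i=1}^d\bar H_\ell(u_i),\qquad\bar H_\ell=\frac{\mathbb E_S[h_\ell(\theta)H_{Z,\ell}]}{h_\ell(e_1)}.$$

We have $h_\ell(e_1)\ge1/2$. On $\{|S|^2\ge d/2\}$, $s_j(\theta)\le(2/d)^{j/2}\sum_iS_i^j$, and the right side has $L^2$ norm at most $Cd^{1-j/2}$. Cauchy–Schwarz therefore gives $\|\bar H_\ell\|_{\mathbb S}\le C\sigma d^{1-\ell/2}$.

**Concentration.** The columns $g_i$ of $G$ are independent, and the variables $\bar H_\ell(g_i)$ are centered. Lemma 4, (2.1), hypercontractivity and Fact 2 with $\beta=\ell/2$ give

$$\|F_\ell\|_p\le\frac1{d\lambda_\ell}\Big\|\sum_i\bar H_\ell(g_i)\Big\|_p\le C\sigma\,\frac{\sqrt{pd}+p^{\ell/2}}{d^{\ell/2}}.$$

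For $2\le p\le d$ and $\ell\in\{4,6\}$, this is at most $C\sigma(\sqrt p\,d^{-3/2}+p^2d^{-2})$. Taking $p=2$ completes the variance bound. Markov's inequality with $p=\max(q,2)$ completes the tail bound. ∎

## Appendix B. Proofs of the Main Results

### B.1 Proof of Lemma 1

We first estimate the mean of an unbounded function by dyadic layering, as in [14]. Suppose $\psi\ge0$ and $\mathbb E\psi(X)^4\le1$. Let $J=\lceil\log_2\sqrt n\rceil$, and query

$$\phi_0=\min(\psi,1),\qquad\phi_j=2^{-j}\big[\min(\psi,2^j)-\min(\psi,2^{j-1})\big],\quad1\le j\le J.$$

Then $\mathbb E\phi_j\le16^{1-j}$ and $\sum_j2^j\phi_j=\min(\psi,2^J)$. The same weighted sum of the answers estimates $\mathbb E\psi$ with error at most

$$8^{-J}+\sum_{j=0}^J2^j\big(n^{-1}+4^{1-j}n^{-1/2}\big)\le13n^{-1/2}.$$

For unit $a$, the integrand in (3.1) has fourth moment at most $C$. Rescaling and treating its positive and negative parts separately, we obtain $\langle T(w,v),a\rangle$ within $\alpha=C/\sqrt n$.

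Split the standard coordinates into $\lceil d/b\rceil$ blocks of size at most $b$. In each block, let $a$ range over a $1/2$-net of the unit sphere of size at most $5^b$. Choose any vector on the block that agrees with all these estimates within $\alpha$. One exists, since the true block qualifies. The error is at most $2\alpha$ in every net direction, so its norm is at most $4\alpha$. The total error is at most $4\alpha\sqrt{2d/b}$. ∎

### B.2 Proof of Theorem 1: Upper Bound

In this subsection, coordinates refer to the basis $u_1,\dots,u_d$. Let $\delta>0$ be a sufficiently small absolute constant. If the constant in $n\ge Cn^*(Q)$ is large enough, then

$$\eta\le\delta\max\{1/d,\ (b/d)^{3/2}\}. \tag{B.1}$$

The first lemma is a version of the robust power method analysis of [5].

**Lemma 6.** *Let $w$ be a unit vector with $|w_i|\ge2\max_{j\ne i}|w_j|$. If $\eta\le\min\{|w_i|^3/100,\ 1/300\}$, then $N_0$ power steps bring $w$ within $5\eta$ of $\pm u_i$.*

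*Proof.* Put $a=|w_i|$, $t=\sqrt{1-a^2}/a$ and $y=\widehat T(w,w)$. Then $|y_i|\ge0.99a^3$ and $|y_j|\le0.135a^3$ for $j\ne i$, so the dominance condition persists. The part of $y$ orthogonal to $u_i$ has norm at most $a^3t/4+\eta$. The next value of $t$ therefore satisfies

$$t'\le(t/4+\eta/a^3)/0.99.$$

If $t\ge1$, then $t'\le t/3$ and $a$ increases. If $t\le1$, then $a^3\ge2^{-3/2}$ and $t'\le0.26t+2.9\eta\le1$. In both cases the condition on $\eta$ persists. Initially $t\le\eta^{-1/3}$, so $t\le5\eta$ after $O(\log(1/\eta))$ steps. The distance to $\pm u_i$ is at most $t$. ∎

Call $\mathcal L$ *accurate* if its elements are within $5\eta$ of distinct columns, up to signs. Let $J$ then be the set of indices of the columns not yet found.

Suppose $\mathcal L$ is accurate. A candidate that passes Step 2 has $\sum_iw_i^4\ge0.9$, so $w_i^2\ge0.9$ for some $i$. The second test in Step 2 forces $i\in J$. By Lemma 6, Step 3 keeps the list accurate. Conversely, a candidate with $\sum_{i\in J}w_i^4\ge0.95$ passes both tests. Call such a candidate *good*.

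**Lemma 7.** *Suppose $\mathcal L$ is accurate and $J\ne\emptyset$. Conditionally on the past, and for any oracle, Step 1 produces a good candidate with probability at least $d^{-C}e^{-b}$.*

*Proof.* We write uniform unit vectors as $z/|z|$, with $z$ standard Gaussian.

**Case $b>d^{1/3}$.** Fix $i\in J$. With probability at least $ce^{-b}$,

$$\sqrt b\le|z_i|\le\sqrt b+1,\qquad\max_{j\ne i}|z_j|\le\sqrt b/2,\qquad\sum_{j\ne i}z_j^2\le2d.$$

On this event $|z_i|/|z|\ge\frac12\sqrt{b/d}$. By (B.1), Lemma 6 applies, and the candidate is good.

**Case $b\le d^{1/3}$.** Now $\eta\le\delta/d$. For a found column $u_i$, put $t_i=|w_i|+|v_i|+5\eta$. Replacing one factor at a time shows that its subtracted term in (3.2) differs from $w_i^2v_iu_i$ by at most $20\eta t_i^2$. Also $\sum_it_i^2\le3(2+25d\eta^2)\le9$. Hence (3.2) is within $181\eta$ of $\sum_{i\in J}w_i^2v_iu_i$.

Let $w_J$ be the restriction of $w$ to $J$. The starting vector has $|w_J|^2\ge1-25d\eta^2\ge0.99$. For any iterate with $|w_J|^2\ge0.99$, put

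$$x=w_J/|w_J|,\qquad M=\sum_ix_i^4\ge1/d,\qquad\Lambda=|x|_1\in[1,\sqrt d].$$

Hölder's inequality gives $M^{-1/2}\le\Lambda$. If $M\ge0.98$, the iterate is good. Suppose $M<0.98$, and let $v=z/|z|$ be the next random vector. Define

$$h=(x_i^2z_i)_{i\in J},\qquad A=|h|_1,\qquad B=|h|/\sqrt M.$$

Then $\mathbb EB^2=1$ and $\mathbb EA^2=2/\pi+(1-2/\pi)M\le0.993$. Jensen's inequality gives $\mathbb EA^4,\mathbb EB^4\le3$. So $D=0.996B^2-A^2$ has $\mathbb ED\ge0.003$ and $\mathbb ED^2\le6$. By Cauchy–Schwarz, $\mathbb P(D\ge0.001)\ge0.002^2/6$. For large $d$, the event

$$\{D\ge0.001,\ |z|\le2\sqrt d\}$$

thus has probability at least $p_0=5\cdot10^{-7}$. On this event, $B\ge1/32$ and $A\le0.998B$.

On the same event, the next iterate is proportional to $h+e$, where $|e|\le\delta_1/\sqrt d$ and $\delta_1=400\delta$. This holds for every valid choice of answers. In particular, $|e|_1\le\delta_1$ and $|e|\le\delta_1\sqrt M\le32\delta_1|h|$. If $\delta_1\le10^{-5}$, the next iterate again has squared mass at least $0.99$ on $J$, and its value of $\Lambda$ satisfies

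$$\Lambda'\le\frac{A+\delta_1}{\sqrt M\,(B-\delta_1)}\le\frac{0.999}{\sqrt M}\le0.999\,\Lambda.$$

Since $0.999^{N_1}\sqrt d<1$, this contraction cannot occur $N_1$ times in a row. A good iterate therefore appears with probability at least $p_0^{N_1}\ge d^{-C}$. ∎

By Lemma 7, the expected number of rounds needed to find all columns is at most $d^{C+1}e^b$. By Markov's inequality, $100d^{C+1}e^b$ rounds suffice with probability at least $0.99$. Since $n\le Q\le e^d$, both $N_0$ and $\log(2n)$ are $O(d)$. By Lemma 1, the total number of queries is at most $d^{C_2}e^{3b}\le d^{C_2}\sqrt Q$ for a constant $C_2$. This is at most $Q$ when $Q\ge d^{2C_2}$. The final error is at most $5\eta$, which proves the theorem. ∎

### B.3 Proof of Theorem 2: Lower Bound

For a query $\phi$, let $p=F(U)$ and $\bar p=\mathbb E_UF(U)$. The oracle returns $\bar p$ whenever this is a valid answer, and returns $p$ otherwise.

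Fix $\phi$ and apply Lemma 3 to $\phi-\bar p$ with $q=2\log Q$. Here $\sigma^2\le\bar p(1-\bar p)$. With probability at least $1-5Q^{-2}$, the difference $\Delta=|p-\bar p|$ satisfies

$$\Delta^2\le\frac{C\bar p(1-\bar p)}{n^*(Q)}\le\frac{p(1-p)+\Delta}{2n}.$$

The last step uses $n\le c\,n^*(Q)$ and the fact that $t(1-t)$ is $1$-Lipschitz on $[0,1]$. It follows that $\Delta\le\max\{1/n,\sqrt{p(1-p)/n}\}$, so $\bar p$ is valid.

Fix the algorithm's random seed and run it with the answers $\bar p$. Its queries and its output $\bar w$ then do not depend on $U$. By a union bound, all these answers are valid with probability at least $1-5/Q$, and in that case the actual output is $\bar w$. Each $u_i$ is uniform on the sphere, so

$$\mathbb P\big(\max_i|\langle\bar w,u_i\rangle|>t\big)\le2de^{-dt^2/2}.$$

Take $t=2\sqrt{\log d/d}$ and average over the seed. ∎

### B.4 Proof of Corollary 1

We follow the comparison argument of [1, 3]. The isometry $(W,a)\mapsto(WU^\top,a)$ preserves the laws of the initialization and the noise, and commutes with clipping. It turns training on $(S,Y)$ into training on $(US,Y)$. The accuracy is therefore unchanged if both training and testing use $(US,Y)$ with $U$ Haar distributed.

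Define a reference run in which the expected clipped gradient is also averaged over the rotation. Its parameters are independent of $U$. Since $US$ is independent of $Y$, its accuracy is at most $1/2$.

Let $\Delta_U(\vartheta)$ be the difference between the two expected gradients. Summing the variance bound of Lemma 3 over coordinates gives $\mathbb E_U|\Delta_U(\vartheta)|^2\le CR^2/d^3$ for every $\vartheta$. By the chain rule, the relative entropy of the reference trajectory with respect to the true trajectory given $U$ is

$$\sum_{t<N}\frac{\mathbb E|\Delta_U(\vartheta_t)|^2}{2\nu^2},$$

where $\vartheta_t$ follows the reference run. Its average over $U$ is at most $CNR^2/(\nu^2d^3)$. Pinsker's and Jensen's inequalities finish the proof. ∎

## Appendix C. Proof of Theorem 3

### C.1 Upper Bound

Let $\mathrm{He}_k(x)$ be the Hermite tensor of order $k$, and let $\kappa_k\ne0$ be the difference between the $k$th moments of $\mu$ and $N(0,1)$. Independence and moment matching give

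$$\mathbb E\,\mathrm{He}_j(X)=0\quad(1\le j<k),\qquad\mathbb E\,\mathrm{He}_k(X)=\kappa_k\sum_iu_i^{\otimes k}.$$

For unit vectors $w,v,a$, set

$$\psi(x)=\big\langle\mathrm{He}_k(x),\ w\otimes w\otimes v\otimes a\otimes I^{\otimes(k-4)/2}\big\rangle.$$

Then $\mathbb E\psi(X)=\kappa_k\langle T(w,v),a\rangle$. The expected derivatives of $\psi$ of orders $1,\dots,k-1$ vanish, and $|\nabla^k\psi|\le k!\,V$ with $V=d^{(k-4)/4}$. Fact 4 gives $\|\psi(X)\|_r\le C_rV$ for every fixed $r$.

Taking $r$ large shows that clipping $\psi$ at $\pm Vd^{\varepsilon/2}$ changes its mean by at most $d^{-2}$. One query then estimates $\mathbb E\psi$ with error at most

$$d^{-2}+2Vd^{\varepsilon/2}\tau=o(d^{-3/2}).$$

Letting $a$ range over the standard basis gives $\widehat T$ with $\eta=\delta/d$. Section B.2 uses the data only through this guarantee, so its argument with $b=1$ proves (i).

### C.2 Lower Bound

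Let $\gamma=\varepsilon/(k+2)$, $q=d^\gamma$ and $\mathcal I=[d-d^{1/2+\gamma},\,d+d^{1/2+\gamma}]$. We show that every query satisfies

$$\mathbb P\big(|F-\mathbb EF|>d^{-(k+2)/4+\varepsilon}\big)\le Ce^{-q}. \tag{C.1}$$

The simulation argument of Section B.3 then proves (ii) for up to $e^{q/2}$ queries.

By Bernstein's inequality, setting $\phi=0$ outside $\{|x|^2\in\mathcal I\}$ changes $F$ uniformly by at most $2\exp(-cd^{2\gamma})$. We make this change. Lemma 2 with $m=k+2$ then handles $F_{\ge k+2}$. Fix $1\le\ell\le k+1$.

**Separating the radius.** When $|S|^2=\rho\in\mathcal I$, write $H_{Z,\ell}(x/\sqrt\rho)=\langle A_\rho,x^{\otimes\ell}\rangle$. By (2.1), $|A_\rho|\le C$. Let $\Pi$ be the orthogonal projection onto symmetric traceless tensors. Let $M(\rho)$ be the density of the tensor-valued measure

$$E\mapsto\mathbb E\big[\Pi S^{\otimes\ell}\,\mathbf 1\{|S|^2\in E\}\big].$$

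Since $\Pi$ commutes with rotations,

$$F_\ell(U)=\int_{\mathcal I}\langle A_\rho,U^{\otimes\ell}M(\rho)\rangle\,d\rho.$$

Lemma 4 extends by linearity from $x^{\otimes\ell}$ to any symmetric tensor $M$. For symmetric traceless $A$, Wick's formula gives $\mathbb E\langle A,G^{\otimes\ell}M\rangle^2=\ell!\,|A|^2|M|^2$. Hypercontractivity and Minkowski's inequality therefore yield

$$\|F_\ell\|_q\le C(q/d)^{\ell/2}\,d^{1/2+\gamma}\operatorname*{ess\,sup}_\rho|M(\rho)|. \tag{C.2}$$

**Bounding $M$.** Put $m_j(t)=\mathbb E[S_1^je^{\mathrm itS_1^2}]$. Let $\beta_j(t)$ be $m_0^j$ times the $j$th formal cumulant of the moment sequence $(m_i/m_0)_i$. This is a polynomial in $m_0,\dots,m_j$, so it is defined and bounded for all $t$. It vanishes for odd $j$ by symmetry.

For Gaussian sources, $\beta_j=0$ for all $j\ge3$. For even $i<k$, Taylor expansion and moment matching show that $m_i(t)$ differs from its Gaussian counterpart by $O(|t|^{(k-i)/2})$. Consequently,

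$$|\beta_j(t)|\le C\min(|t|,1)^{(k-j)_+/2}\qquad(j\ge4).$$

The moment–cumulant formula, which is a polynomial identity in the $m_j$, reads

$$\mathbb E\big[S^{\otimes\ell}e^{\mathrm it|S|^2}\big]=m_0(t)^{d-\ell}\sum_\pi\Big(\prod_{B\in\pi}\beta_{|B|}(t)\Big)\Delta_\pi.$$

Here $\pi$ ranges over partitions of $\{1,\dots,\ell\}$. The tensor $\Delta_\pi$ is the indicator that the indices agree within each block, so $|\Delta_\pi|=d^{|\pi|/2}$. If $\pi$ has a block of size two, then $\Pi\Delta_\pi=0$. After applying $\Pi$, only partitions into even blocks of size at least four remain.

Since $\mu$ has a bounded density, $S_1^2$ has a density bounded by $Cy^{-1/2}$, and this density lies in $L^{3/2}$. By the Hausdorff–Young inequality, $m_0\in L^3$. Also $|m_0(t)|\le e^{-ct^2}$ for $|t|\le1$, and $\sup_{|t|\ge1}|m_0(t)|<1$. Hence, for each fixed $s\ge0$,

$$\int|m_0(t)|^{d-\ell}\min(|t|,1)^s\,dt\le Cd^{-(s+1)/2}.$$

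Fourier inversion bounds $|M(\rho)|$, and (C.2) becomes

$$\|F_\ell\|_q\le Cq^{\ell/2}d^\gamma\sum_\pi\prod_{B\in\pi}d^{-(|B|-1)/2-(k-|B|)_+/4},$$

where the sum is over the remaining partitions. For every $j\ge4$,

$$\frac{j-1}2+\frac{(k-j)_+}4\ge\frac{k+2}4.$$

Thus $\|F_\ell\|_q\le Cd^{\gamma(k+3)/2-(k+2)/4}$. Since $\gamma(k+3)/2<\varepsilon$, Markov's inequality and a union bound over $\ell\le k+1$ prove (C.1). ∎
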